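\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\Fp{\mathbb{F}_p}
\def\bs{\boldsymbol}

\begin{document}

\title{Minimal primes of local cohomology modules}
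\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an arbitrary field, we construct a standard graded unique factorization
domain with a local cohomology module that has infinitely many minimal primes.
The ring has rational singularities in characteristic zero, and is F-regular in
positive characteristic. We prove that no such module exists over a complete
intersection of positive characteristic, or over a local ring of dimension at
most five. We also prove that local cohomology modules over local rings of
dimension four have finitely many associated primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fa$ be an ideal of a commutative Noetherian ring $R$. A question of Huneke
\cite{Hu} asks whether the set $\Ass H^n_\fa(R)$ must be finite. Singh \cite{Si}
gave a counterexample over $\Z$, and Katzman \cite{Ka} gave one over a field.
Singh and Swanson \cite[Theorem 1.1]{SS} then showed that the set can be
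infinite when $R$ is a standard graded factorial hypersurface which has rational
singularities or is F-regular.

These examples left open whether $H^n_\fa(R)$ has finitely many {\it minimal}\/
primes or, equivalently, whether its support is closed. Bhatt and Ma \cite{BM}
recently answered this in the negative. Using line bundles on abelian surfaces,
they constructed counterexamples over normal affine domains of dimension five
and normal local domains of dimension six. We show that the support need not be
closed even under the conditions on singularities and factoriality in \cite{SS}:

\begin{theorem}\label{main}
For every field $K$, there is a standard graded Gorenstein unique factorization
domain $R$ with $[R]_0=K$, and a homogeneous ideal $\fa$, such that
$H^n_\fa(R)$ has infinitely many minimal primes for some $n$.

The ring $R$ has rational singularities if $K$ has characteristic zero, and is
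F-regular otherwise. The module $H^n_\fa(R_\m)$, where $\m$ is the homogeneous
maximal ideal, also has infinitely many minimal primes.
\end{theorem}

Our rings have large dimension and, unlike those of \cite{SS}, are not
constructed as hypersurfaces. In positive characteristic they cannot be
hypersurfaces. Indeed, local cohomology then has finitely many associated primes
over regular rings by Huneke and Sharp \cite{HS}, and has closed support over
hypersurfaces by Hochster and N\'u\~nez-Betancourt \cite{HN} and by Katzman and
Zhang \cite{KZ}. Gintz and Zhang \cite{GZ} extended the latter result to
complete intersections of codimension two. The case of arbitrary codimension,
for which see also \cite{Le}, is settled in \S\ref{ci}:

\begin{theorem}\label{thmci}
Let $S$ be a regular ring of characteristic $p>0$, and let
$R=S/(f_1,\dots,f_c)$ for a regular sequence $f_1,\dots,f_c$. Then
$H^n_\fa(R)$ has closed support for every ideal $\fa$ of $R$ and every $n$.
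\end{theorem}

In characteristic zero we have not been able to decide whether $R$ in
Theorem~\ref{main} can be a hypersurface; see Question~\ref{open}.

There are also affirmative results in small dimension. Over a local ring, Marley
\cite{Mar} proved that there are finitely many associated primes in dimension at
most three, and Huneke, Katz, and Marley \cite{HKM} proved that the support is
closed in dimension at most four. The next case of the first problem is recorded
as open in \cite[Remark 4.2]{SS}, and that of the second is the main remaining
question of \cite{BM}. Both are answered in \S\ref{small}:

\begin{theorem}\label{thmsmall}
Let $R$ be a Noetherian ring, $\fa$ an ideal, $M$ a finitely generated
$R$-module, and $n$ an integer.
\begin{enumerate}
\item If $R$ is local and $\dim R\le4$, or if $R$ is a homomorphic image of an
excellent regular ring and $\dim R\le3$, then $\Ass H^n_\fa(M)$ is finite.
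\item If $R$ is local and $\dim R\le5$, or if $R$ is a homomorphic image of an
excellent regular ring and $\dim R\le4$, then $\Supp H^n_\fa(M)$ is closed.
\end{enumerate}
\end{theorem}

All four bounds are sharp, by \cite{Ka} and \cite[Remark 4.2]{SS} for (1), and
by \cite{BM} for (2).

The proof of Theorem~\ref{main} occupies \S\S\ref{general}--\ref{examples}. As
in \cite{Ka,SS}, the primes come from roots of unity. As in \cite{BM}, they are
minimal because the module vanishes at the generic point of a parameter space,
and invariants are used to discard summands which do not vanish there. We do
this with a torus. The invariant ring of the torus need not be factorial, so we
enlarge the torus to a group without characters.

\section{General constructions}\label{general}

A minimal prime of a module is a minimal element of its support; it is always an
associated prime. For a locally closed set $Z=V(\fb)\setminus V(\fc)$ in
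$\Spec R$, we write $H^n_Z(R)$ for the cohomology of the structure sheaf of
$\Spec R\setminus V(\fc)$ with support in $Z$. It is computed by the tensor
product of the extended \v Cech complex on generators of $\fb$ and the ordinary
\v Cech complex on generators of $\fc$, and it commutes with flat base change.
A closed subset $Z'$ of $Z$ gives an exact sequence
\begin{equation}\label{les}
\cdots\longrightarrow H^n_{Z'}(R)\longrightarrow H^n_Z(R)\longrightarrow
H^n_{Z\setminus Z'}(R)\longrightarrow H^{n+1}_{Z'}(R)\longrightarrow\cdots.
\end{equation}
If $R$ is $\N$-graded and $\fb,\fc$ are homogeneous, we call $Z$ {\it conical}.

\begin{defn}
A finitely generated $K$-algebra is {\it mild}\/ if it has rational
singularities (when $K$ has characteristic zero) or is F-regular (when $K$ has
positive characteristic). It is {\it admissible}\/ if, in addition, it is an
$\N$-graded unique factorization domain with degree zero component $K$.
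\end{defn}

An admissible ring is Cohen-Macaulay and factorial, hence Gorenstein.
Admissibility descends from the algebraic closure of $K$. We use the following
standard facts. A direct summand of a mild domain is mild, \cite{Bo} and
\cite[Proposition 4.12]{HH1}. Localizations at an element, and polynomial
extensions, of mild Gorenstein rings are mild, \cite{HH2,Ve}. If $D$ is
$\N$-graded with $[D]_0=K$, and $D/hD$ is mild and Gorenstein for a homogeneous
nonzerodivisor $h$ of positive degree, then $D$ is mild, \cite{El} and
\cite[\S4]{HH2}.

\begin{lemma}\label{adjoin}
Let $D$ be admissible, and $f\in D$ a nonzero homogeneous element. Let $\mu,\nu$
be monomials in disjoint sets of new variables of positive degree, with
$\deg\mu=\deg\nu=\deg f$. Suppose that $\mu=y_1\cdots y_l$ is squarefree with
$l\ge2$, and that some variable $r$ occurs in $\nu$ with exponent one. Then the
ring $D'$ obtained by adjoining the new variables, subject to $f=\mu+\nu$, is
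admissible and faithfully flat over $D$.
\end{lemma}

\begin{proof}
The ring $D'$ is free over $D$. The polynomials $f-\mu-\nu$ and $f-\nu$ are
linear in $y_1$ and in $r$ respectively, with relatively prime coefficients.
Hence $D'$ is a domain and each $y_i$ is prime in $D'$. Inverting
$y_2\cdots y_l$ gives a localization of a polynomial ring over $D$, so $D'$ is
factorial by Nagata's criterion.

Let $\widetilde D$ be defined instead by the equation $hf=\mu+\nu$, where $h$ is
a further variable of degree one, and the degrees of $y_1$ and $r$ are raised by
one. Then $\widetilde D/(h)=D\otimes_KB$, where $B$ is the hypersurface
$\mu+\nu=0$ over $K$. This is a semigroup ring, and is normal by the Jacobian
criterion, so it is a direct summand of a polynomial ring. Thus
$\widetilde D/(h)$ is mild and Gorenstein, and $\widetilde D$ is mild. Rescaling
$y_1$ and $r$ gives $\widetilde D_h\cong D'[h,h^{-1}]$, so $D'$ is mild.
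\end{proof}

\begin{defn}
A module $H$ over the polynomial ring $K[s,t]$ is {\it scattered}\/ if it is a
torsion module, and $H_{(\pi)}\ne0$ for infinitely many height one primes
$(\pi)$.
\end{defn}

\begin{prop}\label{reduction}
Let $D$ be an admissible $K$-algebra containing a polynomial ring $K[s,t]$.
Suppose that $H^c_W(D)$ is scattered for some $c$ and some conical locally
closed set $W$. Then Theorem~\ref{main} holds for $K$.
\end{prop}

\begin{proof}
Choose homogeneous generators of $D$, and rescale the grading so that their
degrees are at least two. Apply Lemma~\ref{adjoin} to each generator in turn,
with $\mu$ and $\nu$ products of distinct variables of degree one. The result is
a standard graded admissible ring which is faithfully flat over $D$. We may
therefore assume that $D$ is standard graded.

Write $W=V(\fb)\setminus V(\fc)$, let $N$ exceed the number of generators of
$\fb+\fc$, and set
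$$
R=D[z_1,\dots,z_N],\qquad \fa=\fb R+\fc\,(z_1,\dots,z_N)R.
$$
The complement of $V(\fb+\fc)$ in $V(\fa)$ is $W\times\{0\}$. Since
$H^i_{\fb+\fc}(R)=0$ for $i\ge N$, the sequence \eqref{les} gives
$$
H^{c+N}_\fa(R)\cong H^c_W(D)\otimes_KH^N_{(z_1,\dots,z_N)}(K[z_1,\dots,z_N]).
$$
This module is scattered. If its localization at $(\pi)$ is nonzero, it has a
minimal prime whose contraction to $K[s,t]$ lies in $(\pi)$. The contraction is
nonzero as the module is torsion, so it equals $(\pi)$. Hence there are
infinitely many minimal primes. They are associated primes of a graded module,
so they are contained in $\m$.
\end{proof}

We record one fact from invariant theory. Let $G$ be a linearly reductive group
whose identity component is a torus $T$, acting on a finitely generated
$\N$-graded $K$-algebra $A$ by graded automorphisms. A geometric point of
$\Spec A$ is {\it stable}\/ if it has a closed orbit and a finite stabilizer.
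Equivalently, no nontrivial cocharacter of $T$ pairs nonnegatively with the
characters of all the eigenfunctions that are nonzero at the point. The stable
locus is the preimage of an open subset of $\Spec A^G$, which is its geometric
quotient, \cite[Chapter 1]{MFK}. Consequently a $G$-invariant conical locally
closed set $Z$ of stable points is the preimage of a conical locally closed set
$W\subseteq\Spec A^G$. Taking invariants of \v Cech complexes gives
\begin{equation}\label{git}
H^n_W(A^G)\cong H^n_Z(A)^G.
\end{equation}

\section{Graded components and roots of unity}\label{roots}

Fix an integer $e\ge1$, and set
$$
g_1(a,b)=\prod_{i=0}^{e-1}(s^ia-t^ib),\qquad
g_2(a,b)=\prod_{i=e}^{2e-1}(s^ia-t^ib).
$$
Let $S=K[s,t,u,v,x,y,w_1,w_2,z_1,z_2]$, with the following $\Z^2$-grading. We
refer to its degrees as {\it weights}, and order them componentwise.
$$
\begin{array}{c|c|c|c|c}
s,t & x,v & u,y & w_1,z_2 & w_2,z_1\\ \hline
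(0,0)&(1,0)&(0,1)&(e,0)&(0,e)
\end{array}
$$
The polynomials $F_i=g_i(ux,vy)-w_iz_i$ have weight $(e,e)$. Set
$$
H=H^3_{(x,y,w_1w_2)}\big(S/(F_1,F_2)\big).
$$
The substitution $a=ux$, $b=vy$ below is the device of
\cite[Proposition 2.2]{SS}.

\begin{lemma}\label{basic}
For each $\lambda\in\N^2$, the $K[s,t]$-module $H_\lambda$ is torsion. It is
scattered if $K$ has positive characteristic, or if $\lambda\le(e-2,e-2)$.
\end{lemma}

\begin{proof}
Let $B=K[s,t,a,b]$, and write $k^+=\max(k,0)$. The ring $S/(F_1,F_2)$ is
obtained from $B$ by adjoining variables with $ux=a$, $vy=b$, and $w_iz_i=g_i$.
Hence it equals
$$
\bigoplus_{n,m,k_1,k_2\in\Z}B\,a^{n^+}b^{m^+}g_1^{k_1^+}g_2^{k_2^+}\,
x^{-n}y^{-m}w_1^{-k_1}w_2^{-k_2},
$$
and the \v Cech complex gives
$$
H=\bigoplus_{n,m\ge1,\ k_1,k_2\in\Z}
\frac{B}{\big(a^n,\,b^m,\,g_1^{k_1^+}g_2^{k_2^+}\big)}\,
x^{-n}y^{-m}w_1^{-k_1}w_2^{-k_2}.
$$
In this summand, a form of degree $d$ in $a,b$ has weight
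$(d-n-ek_1,\,d-m-ek_2)$.

Extend scalars to $K(s,\rho)$, where $\rho^2=t/s$, and replace $b$ by
$\rho^{1-2e}b$. Up to scalars, $g_1$ and $g_2$ now have coefficients in
$K[\rho]$, and reduce modulo $\rho$ to $b^e$ and $a^e$ respectively. If a
monomial $a^ib^j$ is not in $(a^n,b^m,b^{ek_1^+}a^{ek_2^+})$, then either $i<n$
and $j<ek_1$, or $j<m$ and $i<ek_2$. So this ideal contains all forms of degree
$d\ge\max(n+ek_1,m+ek_2)$. The rank of a matrix cannot increase under
specialization, so the same holds for $(a^n,b^m,g_1^{k_1^+}g_2^{k_2^+})$ over
$K(s,\rho)$. This proves the first assertion.

Let $n\ge2e$ be invertible in $K$, and let $\pi\in K[s,t]$ be the homogenization
of an irreducible factor of the $n$th cyclotomic polynomial. In the residue
field $\kappa$ of $(\pi)$, the element $t/s$ is a primitive $n$th root of unity,
so $g_1g_2$ divides $a^n-b^n$ in $\kappa[a,b]$. Let $q=1$ in characteristic
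zero, and let $q$ be any power of $p$ in characteristic $p$. Then
$$
\kappa[a,b]/\big(a^{nq},b^{nq},(g_1g_2)^q\big)
=\kappa[a,b]/\big(a^{nq},(g_1g_2)^q\big)
$$
is a complete intersection with socle in degree $nq+2eq-2$. The summand of $H$
with indices $(nq,nq,q,q)$ therefore shows that $H_{(eq-2,eq-2)}$ is nonzero at
$(\pi)$. Multiplication by $x$ and by $y$ is surjective on $H$, so $H_\lambda$
is nonzero at $(\pi)$ for all $\lambda\le(eq-2,eq-2)$. Distinct $n$ give
distinct primes $(\pi)$.
\end{proof}

We next allow additional variables and equations, and pass to a support from
which the unstable points can be excluded. Let $P=S[\xi,\eta]$, where $\xi$ and
$\eta$ are finite sets of variables with weights in $\N^2$ and $-\N^2$
respectively. Let $\theta$ be the sum of the weights of the variables in $\xi$,
and set
$$
I=(x,y,w_1w_2,\xi),\qquad c=3+|\xi|.
$$
For $j=1,2$, let $J_j$ be generated by the variables whose weights have positive
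$j$th coordinate.

\begin{prop}\label{perturb}
Let $A=P/(\Phi_1,\dots,\Phi_k)$, where the $\Phi_i$ form a regular sequence.
Assume the following.
\begin{enumerate}
\item For $i=1,2$, the element $\Phi_i$ has weight $(e,e)$, and
$\Phi_i-s^\epsilon F_i\in(\xi)\cap(\eta)$ for some $\epsilon\ge0$. For $i\ge3$,
the element $\Phi_i$ belongs to $(\eta)$ and has weight in $-\N^2$.
\item A torus $T$ acts on $P$ by scaling the variables, fixing $s$ and $t$, and
the $\Phi_i$ are eigenvectors. The weights are given by a subtorus $\Gm^2$ of
$T$, and all Laurent monomials of weight zero in the variables of $S[\xi]$ are
$T$-invariant.
\item The monomial ideal $\fb$ satisfies $\hgt(I+\fb)A\ge c+2$.
\end{enumerate}
Set $Z=V(I)\setminus V(J_1J_2\fb)\subseteq\Spec A$. If $H_\theta$ is scattered,
then so is $H^c_Z(A)^T$.
\end{prop}

\begin{proof}
We first show that $H^c_I(A)^T$ is scattered. As $I$ has $c$ generators,
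$H^c_I(A)$ is the quotient of
$$
H^c_I(P)=H^3_{(x,y,w_1w_2)}(S)\otimes_KH^{|\xi|}_{(\xi)}(K[\xi])\otimes_KK[\eta]
$$
by the multiples of the $\Phi_i$. Filter $H^c_I(P)$ by the annihilators of the
powers of $(\xi)$. Each successive quotient is a direct sum of copies of
$H^3_{(x,y,w_1w_2)}(S)$, multiplied by Laurent monomials with weights in
$-\N^2$, and $\Phi_i$ acts on it as $s^\epsilon F_i$ for $i=1,2$. By
Lemma~\ref{basic} and induction along the filtration, every element of weight
zero in $H^c_I(P)\otimes_{K[s,t]}K(s,t)$ is a sum of multiples of $\Phi_1$ and
$\Phi_2$. Thus $H^c_I(A)^T$ is torsion.

The ring $A$ maps onto $P/(F_1,F_2,\eta)$. Hence $H^c_I(A)^T$ maps onto the
invariants of $H\otimes_KH^{|\xi|}_{(\xi)}(K[\xi])$. These contain a copy of
$H_\theta$, multiplied by the inverse of the product of the variables $\xi$. So
$H^c_I(A)^T$ is scattered.

We now compare $V(I)$ with $Z'=V(I)\setminus V(J_1J_2)$, by a weight estimate of
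the kind used in \cite{Te}. The set $Z'$ is obtained from $V(I)$ by removing
first $Y_1=V(I+J_1)$ and then $Y_2=V(I+J_2)\setminus V(J_1)$. Let $N_j$ be the
unique nonzero module $H^i_{J_j}(P)$. The cohomology $H^*_{Y_j}(A)$ is computed
by the Koszul complex on the $\Phi_i$, tensored with a complex of localizations
of $N_j$ at monomials in the variables of $S[\xi]$. Such a localization is zero
if the monomial involves a variable in $J_j$. Otherwise, the $j$th coordinates
of its weights are at most $-(2e+2)$, since the variables of $S$ in $J_j$
contribute this amount, and all other contributions are nonpositive. The Koszul
complex raises this coordinate by at most $2e$. So $H^*_{Y_j}(A)$ vanishes in
weight zero, and \eqref{les} gives $H^c_I(A)^T\cong H^c_{Z'}(A)^T$.

Finally, $A$ is Cohen-Macaulay and $Z'\setminus Z$ has codimension at least
$c+2$. Hence $H^c_{Z'}(A)\cong H^c_Z(A)$, again by \eqref{les}.
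\end{proof}

\section{Factorial examples}\label{examples}

By Proposition~\ref{reduction}, Theorem~\ref{main} follows from the two theorems
of this section. We use the familiar fact that if a group with no nontrivial
characters acts on a factorial algebra whose units are constants, then the
invariant ring is factorial. Indeed, the group permutes the prime factors of an
invariant, and the product over each orbit is a semi-invariant, hence an
invariant.

\begin{theorem}\label{charzero}
If $K$ has characteristic zero, there is an admissible $K$-algebra
$D\supseteq K[s,t]$ with a conical locally closed set $W$ such that $H^9_W(D)$
is scattered.
\end{theorem}

\begin{proof}
Take $e=5$, and consider
$$
C=\frac{S[\alpha_1,\alpha_2,\alpha_3,\beta_1,\beta_2,\beta_3,r_1,r_2]}
{\big(F_1-r_1(\alpha_1\beta_1)^5,\ F_2-r_2(\alpha_2\beta_2)^5\big)},
$$
where the $\alpha_i$, $\beta_i$, and $r_i$ have weights $(1,0)$, $(0,1)$, and
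$(0,0)$ respectively. The ring $C$ is also $\N$-graded: give $z_1,z_2,r_1,r_2$
the degrees $19,44,10,35$, and all other variables degree one.

Let $\Gamma$ be the alternating group on five letters, and let $A$ be the tensor
product over $K[s,t]$ of copies $C_\gamma$ of $C$, one for each
$\gamma\in\Gamma$. Repeated application of Lemma~\ref{adjoin}, with
$f=g_i(ux,vy)$, $\mu=w_iz_i$, and $\nu=r_i(\alpha_i\beta_i)^5$, shows that $A$
is admissible. The group $\Gamma$ permutes the factors by translation, and the
weights on the factors give an action of the torus
$$
T=\Big\{(\tau_\gamma)\in(\Gm^2)^\Gamma\ \Big|\ \prod_\gamma\tau_\gamma=1\Big\}.
$$
Set $G=T\rtimes\Gamma$ and $D=A^G$. The character group of $T$ is
$(\Z^\Gamma/\Z)^2$. It has no nonzero $\Gamma$-invariants, since
$\Hom(\Gamma,\Z)=0$. As $\Gamma$ is perfect, $G$ has no nontrivial characters,
so $D$ is factorial. It is a direct summand of $A$, and is therefore admissible.

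Fix $\sigma\ne1$ in $\Gamma$, and give $A$ the weights of the subtorus which
acts by $\tau$ on $C_1$, by $\tau^{-1}$ on $C_\sigma$, and trivially on the
other factors. We apply Proposition~\ref{perturb}, taking for $S$ the copy in
$C_1$, for $\xi$ the variables $\alpha_i,\beta_i$ of $C_1$, and for $\eta$ all
remaining variables. Conditions (1) and (2) hold, $c=9$, and $\theta=(3,3)$.
Thus $H_\theta$ is scattered by Lemma~\ref{basic}. Set
$$
\fb=\prod_{\gamma\ne1}(\alpha_1,\alpha_2,\alpha_3)_\gamma\,
(\beta_1,\beta_2,\beta_3)_\gamma,
$$
where the subscript indicates the factor. In each fiber of $C$ over $K[s,t]$,
the ideal $I$ has height $8$, while $(\alpha_1,\alpha_2,\alpha_3)$ and
$(\beta_1,\beta_2,\beta_3)$ have height $3$. So $\hgt(I+\fb)A\ge11$, and
$H^9_Z(A)^T$ is scattered.

The points of $Z$ are stable. To see this, let $(\lambda_\gamma)$ be a
cocharacter of $T$, so that $\lambda_\gamma\in\Z^2$ and $\sum\lambda_\gamma=0$,
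and suppose it pairs nonnegatively with the nonvanishing coordinates of a point
of $Z$. Since the point is not in $V(\fb)$, we have $\lambda_\gamma\ge0$ for
$\gamma\ne1$, and so $\lambda_1\le0$. Since the point is not in $V(J_1J_2)$,
this forces $\lambda_1=0$, and then all $\lambda_\gamma$ are zero.

On $Z$, the variables $\alpha_i$ vanish simultaneously in the factor $C_1$, and
in no other factor. Hence each translate $\gamma Z$ is disjoint from the
closures of the others. Their union is the preimage of a conical locally closed
set $W\subseteq\Spec D$, and \eqref{git} gives
$$
H^9_W(D)\cong\Big(\bigoplus_{\gamma\in\Gamma}H^9_{\gamma Z}(A)\Big)^G
\cong H^9_Z(A)^T.\qedhere
$$
\end{proof}

The group $G$ above is not linearly reductive in small characteristics. In
positive characteristic we use $\SL_2\times\SL_2$ instead, taking advantage of
the fact that Lemma~\ref{basic} then imposes no bound on $\theta$. We need
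Hashimoto's theorem \cite{Ha}: if a connected reductive group over an
algebraically closed field of positive characteristic acts linearly on a
polynomial ring $\Pi$ which has a good filtration, then the invariant ring is
strongly F-regular. The higher cohomology of the group with coefficients in such
a ring $\Pi$ vanishes, \cite[II.4]{Ja}. For the group $\prod\SL(V_i)$, the
coordinate ring of a direct sum of trivial representations, spaces $V_i$, and
spaces $\Hom(V_i,V_j)$ has a good filtration. This follows from the Cauchy
filtration and the tensor product theorem, \cite[II.4.21]{Ja}.

\begin{theorem}\label{charp}
If $K$ has positive characteristic, there is an admissible $K$-algebra
$D\supseteq K[s,t]$ with a conical locally closed set $W$ such that $H^n_W(D)$
is scattered for some $n$.
\end{theorem}

\begin{proof}
Take $e=1$. Let $V_1=V_2=K^2$ and $G=\SL(V_1)\times\SL(V_2)$. Let $P$ be the
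polynomial ring over $K[s,t]$ in the entries of the following generic objects:
\begin{itemize}
\item matrices $\bs x,\bs v,\bs w_1,\bs z_2,\bs\alpha_1,\dots,\bs\alpha_6$ in
$\Hom(V_2,V_1)$;
\item column vectors $\bs u,\bs y,\bs z_1,\bs w_2,\bs\beta_1,\dots,\bs\beta_6$
in $V_2$;
\item column vectors $\bs q_{ij}$ in $V_1$ and scalars $r_{ij}$, for $i=1,2$ and
$1\le j\le8$.
\end{itemize}
Let $A$ be the quotient of $P$ by the four entries of the vectors
\begin{equation}\label{eqs}
s(\bs x\bs u-\bs v\bs y-\bs w_1\bs z_1)-\sum_jr_{1j}\bs q_{1j},\qquad
s(s\bs x\bs u-t\bs v\bs y-\bs z_2\bs w_2)-\sum_jr_{2j}\bs q_{2j}.
\end{equation}
The group $G$ acts on $A$. Let $\widetilde A$ be obtained from $A$ by adjoining
the entries of generic matrices $E_i\in\End(V_i)$ for $i=1,2$, and set
$D=\widetilde A^G$. These rings are $\N$-graded, where $r_{1j}$ and the entries
of $\bs z_2$ have degree two, $r_{2j}$ has degree three, and all other variables
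have degree one.

\smallskip
{\it The ring $D$ is admissible.} For this we may assume that $K$ is
algebraically closed. The ring $\widetilde A/(s)$ is a polynomial ring over
$B\otimes_KB$, where
$$
B=K[r_1,\dots,r_8,\bs q_1,\dots,\bs q_8]\Big/\Big(\sum r_j\bs q_j\Big).
$$
The ring $B$ is a complete intersection of two quadrics which is smooth outside
$V(r_1,\dots,r_8)$, so it is a normal domain. It follows that $s$ and the
entries of \eqref{eqs} form a regular sequence. Differentiating with respect to
the $\bs q_{ij}$ shows that at a singular point of $\widetilde A$, either all
$r_{1j}$ or all $r_{2j}$ vanish. So the singular locus has codimension at least
four, and the graded complete intersection $\widetilde A$ is factorial by
Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA}. Hence $D$ is factorial.

Let $V_3=K^7$. Given $\varphi\in\Hom(K^8,V_3)$ and $\psi\in\Hom(V_3,V_1)$, let
the $r_j$ be the signed maximal minors of $\varphi$, and let the $\bs q_j$ be
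the columns of $\psi\varphi$. This defines a map
$$
B\longrightarrow K\big[\Hom(K^8,V_3)\oplus\Hom(V_3,V_1)\big]^{\SL(V_3)}.
$$
It is surjective by the first fundamental theorem \cite{DP}. It is injective,
since every closed point of $\Spec B$ with some $r_j\ne0$ arises in this way.
Thus $\widetilde A/(s)=\Pi^{\SL_7\times\SL_7}$ for a polynomial ring $\Pi$ which
has a good filtration for $G'=G\times\SL_7\times\SL_7$. The ring
$(\widetilde A/(s))^G=\Pi^{G'}$ is F-regular by Hashimoto's theorem, and is
factorial, hence Gorenstein. Moreover, $H^1(G,\widetilde A/(s))$ injects into
$H^1(G',\Pi)=0$ by inflation. So $s$ acts surjectively on the $\N$-graded module
$H^1(G,\widetilde A)$, which must then be zero. Consequently $D/sD=\Pi^{G'}$,
and $D$ is F-regular.

\smallskip
{\it Torus invariants.} Let $T\subset G$ be the diagonal torus. Identify its
character group with $\Z^2$ in such a way that the entries of a vector in $V_1$,
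a vector in $V_2$, and a matrix in $\Hom(V_2,V_1)$ have the respective weights
$$
\begin{bmatrix}(1,1)\\(-1,-1)\end{bmatrix},\qquad
\begin{bmatrix}(0,1)\\(0,-1)\end{bmatrix},\qquad
\begin{bmatrix}(1,0)&(1,2)\\(-1,-2)&(-1,0)\end{bmatrix}.
$$
Identify the variables $x,v,w_1,z_2,u,y,z_1,w_2$ of $S$ with the top left
entries of the corresponding boldface symbols. Let $\xi$ consist of all other
top row entries, and let $\eta$ consist of the bottom row entries and the
$r_{ij}$. The top entries of \eqref{eqs} are congruent to $sF_1$ and $sF_2$
modulo $(\xi)\cap(\eta)$. The bottom entries lie in $(\eta)$ and have weight
$(-1,-1)$.

Let $\fb$ be the product of the ideal generated by the bottom right entries of
the $\bs\alpha_j$ and the ideal generated by the bottom entries of the
$\bs\beta_j$. Then $I+\fb$ has height $c+6$ in $P$, and so has height at least
$c+2$ in $A$. By Lemma~\ref{basic} and Proposition~\ref{perturb}, the module
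$H^c_Z(A)^T$ is scattered. At each point of $Z$, there are nonvanishing
coordinates of weights $(-1,0)$ and $(0,-1)$ and, for $j=1,2$, one whose weight
lies in $\N^2$ and has positive $j$th coordinate. So the points of $Z$ are
stable for $T$. By \eqref{git}, there is a conical locally closed set
$W'\subseteq\Spec A^T$ with $H^c_{W'}(A^T)$ scattered.

\smallskip
{\it Passage to $D$.} Let $\Lambda=K[\tr E_1,\det E_1,\tr E_2,\det E_2]$, a
subring of $D$. Setting $\tr E_i=\lambda_i+\mu_i$ and $\det E_i=\lambda_i\mu_i$
defines an \'etale $\Lambda$-algebra
$$
\Lambda'=K[\lambda_1,\mu_1,\lambda_2,\mu_2,
(\lambda_1-\mu_1)^{-1},(\lambda_2-\mu_2)^{-1}].
$$
Over $\Lambda'$, giving $E_i$ is equivalent to giving the rank one idempotent
$(E_i-\mu_i)/(\lambda_i-\mu_i)$, and the scheme of pairs of such idempotents is
$G/T$. Since invariants commute with flat base change, we have graded
isomorphisms
$$
D\otimes_\Lambda\Lambda'\cong\big(A\otimes_KK[G/T]\big)^G\otimes_K\Lambda'
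\cong A^T\otimes_K\Lambda'.
$$
The resulting \'etale map $\Spec(A^T\otimes_K\Lambda')\to\Spec D$ takes
$V(\mu_1,\mu_2)$ isomorphically onto the subscheme
$V(\det E_1,\det E_2)\setminus V(\tr E_1\tr E_2)$. Let $W$ be the image of
$W'\times V(\mu_1,\mu_2)$, which is conical and locally closed. By \'etale
excision,
$$
H^{c+2}_W(D)\cong H^c_{W'}(A^T)\otimes_KH^2_{(\mu_1,\mu_2)}(\Lambda'),
$$
and this module is scattered.
\end{proof}

\section{Complete intersections}\label{ci}

The proof of Theorem~\ref{thmci} has two parts. We first convert the vanishing
of one Koszul cohomology module into vanishing in all higher degrees, for a
truncated complex. We then use the Frobenius functor to show that the latter is
an open condition. The second part is in the spirit of the arguments of Arapura
\cite{Ar} and Totaro \cite{To} on partial positivity.

\begin{proof}[Proof of Theorem~\ref{thmci}]
Let $I=(g_1,\dots,g_m)$ be the preimage of $\fa$ in $S$, and let $C$ be the
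extended \v Cech complex on the $g_i$. View $S$ as an algebra over
$A=\Fp[T_1,\dots,T_c]$ by $T_i\mapsto f_i$, and set $A_q=A/(T_1^q,\dots,T_c^q)$.
For a complex $X$ of $S$-modules, $\Ext^i_A(A_q,X)$ is the Koszul cohomology
$H^i(f_1^q,\dots,f_c^q;X)$. In particular, with $j=n+c$,
$$
H^n_\fa(R)\cong\Ext^j_A(\Fp,C).
$$
Suppose that this module vanishes at a prime $\p$ of $S$. We show that it
vanishes in a neighborhood of $\p$, and may freely invert elements outside $\p$.

By induction on length, $\Ext^j_A(A_q,C_\p)=0$ for all $q$. The cohomology of
$C$ is $(T_1,\dots,T_c)$-torsion, so the direct limit of these modules is
$H^j(C_\p)$. Thus $H^j_I(S)_\p=0$. As $\Ass H^j_I(S)$ is finite by \cite{HS}, we
may assume that $H^j(C)=0$. Let $X=\tau^{<j}C$ be the canonical truncation. The
cone of $X\to C$ has cohomology only in degrees greater than $j$, so
$$
\Ext^j_A(\Fp,X)\cong\Ext^j_A(\Fp,C).
$$

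Let $J$ be a minimal injective resolution of $X_\p$ over $A$. Each $J^i$ is a
direct sum of copies of the injective hull of $\Fp$, and has socle
$\Ext^i_A(\Fp,X_\p)$. Hence $J^j=0$. Then $J^{>j}$ is a direct summand of $J$,
and is an acyclic complex of injective modules which is bounded below. It is
split exact, and so
\begin{equation}\label{rigid}
\Ext^i_A(\Fp,X)_\p=0\quad\text{for all}\quad i\ge j.
\end{equation}

Let $X_e$ be the truncation $\tau^{<j}$ of the cohomological Koszul complex on
$g_1^{p^e},\dots,g_m^{p^e}$. These are bounded complexes of finitely generated
$S$-modules, with direct limit $X$. The Frobenius functor $F$ is exact since $S$
is regular, so $F^e$ takes the map $X_r\to X_{r'}$ to the map
$X_{e+r}\to X_{e+r'}$. By \eqref{rigid} and finite generation, we may choose
$0=r_0<r_1<\dots<r_c$, and localize, so that the maps
$$
\Ext^i_A(\Fp,X_{r_k})\longrightarrow\Ext^i_A(\Fp,X_{r_{k+1}})
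$$
are zero for $i\ge j$ and $0\le k<c$. Applying $F^e$ to these maps of Koszul
cohomology shows that, for every $q=p^e$ and the same $i,k$, the maps
\begin{equation}\label{ghost}
\Ext^i_A(A_q,X_{e+r_k})\longrightarrow\Ext^i_A(A_q,X_{e+r_{k+1}})
\end{equation}
are zero.

Fix $q=p^e$. We claim that for $0\le k\le c$ and every finitely generated
$A_q$-module $M$, the map
$$
\Ext^i_A(M,X_e)\longrightarrow\Ext^i_A(M,X_{e+r_k})
$$
is zero whenever $i\ge j+c-k$. For $k=0$ the source vanishes, since $X_e$ lies
in degrees less than $j$ and $A$ has global dimension $c$. Assume the claim for
some $k<c$, and let $i\ge j+c-k-1$. As $A_q$ is Artinian and Gorenstein, there
is an exact sequence $0\to M\to L\to M'\to0$ with $L$ a free $A_q$-module of
finite rank. It gives exact sequences
$$
\Ext^i_A(L,-)\longrightarrow\Ext^i_A(M,-)\longrightarrow\Ext^{i+1}_A(M',-).
$$
By the claim for $M'$, the image in $\Ext^i_A(M,X_{e+r_k})$ of any class in
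$\Ext^i_A(M,X_e)$ comes from $\Ext^i_A(L,X_{e+r_k})$. By \eqref{ghost}, it maps
to zero in $\Ext^i_A(M,X_{e+r_{k+1}})$. This proves the claim.

Take $k=c$, $i=j$, and $M=\Fp$. Since $e$ is arbitrary, the direct limit
$\Ext^j_A(\Fp,X)$ is zero, as required.
\end{proof}

This argument has no evident analogue in characteristic zero, where the
construction of Theorem~\ref{charzero} does not yield a complete intersection
either. We therefore leave open:

\begin{question}\label{open}
Can a local cohomology module of a hypersurface, or of a complete intersection,
over a field of characteristic zero have infinitely many minimal primes?
\end{question}

\section{Rings of small dimension}\label{small}

Let $\cd(\fa,M)$ be the largest $i$ with $H^i_\fa(M)\ne0$. For finitely
generated modules, $\cd(\fa,N)\le\cd(\fa,M)$ whenever $\Supp N\subseteq\Supp M$,
\cite{DNT}. We use the Hartshorne-Lichtenbaum theorem: for a module $M$ of
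dimension $d$ over a complete local ring $(R,\m)$, one has $H^d_\fa(M)\ne0$ if
and only if $\fa+\q$ is $\m$-primary for some $\q\in\Supp M$ with
$\dim R/\q=d$. We also use Grothendieck's connectedness theorem: if $L$ is a
complete local domain of dimension three and $x$ is a nonunit, then the
punctured spectrum of $L/xL$ is connected. For these, see
\cite[Chapters 8 and 19]{BS}.

\begin{lemma}\label{spread}
Let $\p$ be a prime of height at most three in an excellent ring $R$, and let
$k\in\{1,2\}$. If $\cd(\fa,R_\p)\le k$, then $\cd(\fa,R_f)\le k$ for some
$f\notin\p$.
\end{lemma}

\begin{proof}
The condition $\cd(\fa,R)\le1$ says that $\Spec R\setminus V(\fa)$ is affine,
and affineness spreads out from $R_\p$ to a neighborhood, \cite[8.10.5]{EGA}.
This settles $k=1$.

Let $k=2$. Passing to the normalizations of the irreducible components, and to
the finitely many primes over $\p$, we may assume that $R$ is a normal domain
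and $0\ne\fa\subseteq\p$. If $\hgt\p\le2$, then $\fa R_\p$ is generated up to
radical by two elements, and this holds in a neighborhood. So assume
$\hgt\p=3$. Then $\fa R_\p$ is not $\p R_\p$-primary.

Write $\fa=(a_1,\dots,a_m)$, and set $R'=R[T_1,\dots,T_m]$ and $x=\sum a_iT_i$.
Let $L$ be the completion of $R'_{\p R'}$, a normal domain of dimension three.
Outside $V(\fa)$, the ring $R'/(x)$ is smooth over $R$, hence normal. By
excellence, $L/xL$ is also normal outside $V(\fa)$. Suppose that $\q$ is a
minimal prime of $xL$ with $\fa L+\q$ primary to the maximal ideal. Then the
punctured spectrum of $L/\q$ lies in the normal locus of $L/xL$, and so meets no
other component. Connectedness gives $V(\q)=V(xL)\supseteq V(\fa L)$. Thus
$\fa L$ is primary to the maximal ideal, a contradiction.

It follows that $\cd(\fa,L/xL)\le1$. By the case $k=1$, there is
$g\notin\p R'$ with $\cd(\fa,R'_g/(x))\le1$. For $i\ge3$, the element
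$x\in\fa R'$ therefore acts injectively on $H^i_\fa(R'_g)$, so this module is
zero. If $f\notin\p$ is a coefficient of $g$, then $R'_{fg}$ is faithfully flat
over $R_f$, and so $\cd(\fa,R_f)\le2$.
\end{proof}

The next lemma is a form of generic freeness for local cohomology; compare
\cite{Sm}.

\begin{lemma}\label{generic}
Let $R$ be a homomorphic image of a regular ring, $\p$ a prime, and $M$ a
finitely generated module. There is $f\notin\p$ such that no module
$H^n_\p(M)_f$ has an associated prime other than $\p R_f$.
\end{lemma}

\begin{proof}
We may assume that $R$ is regular. After inverting an element outside $\p$, the
ideal $\p$ is generated by a regular sequence of length $c$, and $M$ has a
finite free resolution $F$. By generic freeness for associated graded modules,
we may also assume that $\p^kN/\p^{k+1}N$ is projective over $R/\p$ for all $k$,
and for each of the finitely many nonzero modules $N=\Ext^i_R(M,R)$.

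Set $E=H^c_\p(R)$. Then $\Ass E=\{\p\}$, and
$\Ext^l_R(R/\p,E)=\Ext^{l+c}_R(R/\p,R)=0$ for $l>0$. Since $E$ is $\p$-torsion,
we get
$$
\Ext^l_R(N,E)=\varinjlim_k\Ext^l_R(N/\p^kN,E)=0\quad\text{for}\quad l>0
$$
and each $N$ as above. Consequently
$$
H^n_\p(M)\cong H_{c-n}(F\otimes_RE)\cong\Hom_R\big(\Ext^{c-n}_R(M,R),E\big),
$$
and this embeds in a finite direct sum of copies of $E$.
\end{proof}

\begin{prop}\label{nodense}
Let $R$ be a homomorphic image of an excellent regular ring, and $M$ a finitely
generated module. Let $\p$ be a prime such that either $\hgt\p\le2$, or
$\hgt\p=3$ and $H^n_\fa(M)_\p=0$. Then there is $f\notin\p$ which belongs to
every associated prime of $H^n_\fa(M)$ that strictly contains $\p$.
\end{prop}

\begin{proof}
For $n\le1$ the set $\Ass H^n_\fa(M)$ is finite by \cite{BF}, so let $n\ge2$. We
may assume that $M$ is faithful and that $\fa\subseteq\p$.

We may replace $(R,\p)$ by an \'etale neighborhood $(R',\p')$ with $\p R'=\p'$.
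Indeed, \'etale maps are open, and a prime of $R'$ lying over an associated
prime of an $R$-module is associated to the extended module. The minimal primes
of the henselization of $R_\p$ remain prime in the completion,
\cite[18.9.2]{EGA}, and are defined over some \'etale neighborhood. We may thus
assume that each minimal prime $\q$ of $R$ is contained in $\p$, and that the
completion of $(R/\q)_\p$ is a domain.

Let $\fb$ be the intersection of the minimal primes $\q$ for which
$(\fa+\q)R_\p$ is $\p R_\p$-primary, and let $\fc$ be the intersection of the
others. Set $N=H^0_\fc(M)$. Then $\Supp N=V(\fc)$, and $M/N$ is killed by a
power of $\fb$. After localizing, we have $H^i_\fa(M/N)=H^i_\p(M/N)$ for all
$i$. It suffices to find $f\notin\p$ with $\cd(\fa,N_f)<n$, for then
$H^n_\fa(M)_f\cong H^n_\p(M/N)_f$, and Lemma~\ref{generic} applies.

The Hartshorne-Lichtenbaum theorem gives $\cd(\fa,N_\p)<\hgt\p$. Applying
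Lemma~\ref{spread} to $R/\fc$, we are done unless $\hgt\p=3$ and $n=2$. In that
case we are done provided $H^2_\fa(N_\p)=0$, which we now prove. Since
$H^2_\fa(M)_\p=0$, the module $H^2_\fa(N_\p)$ is a homomorphic image of
$H^1_\fa(M/N)_\p$. It is therefore killed by a power of $\fb$, and so by an
element $x$ outside the minimal primes of $N$.

Replace $R$ by the completion of $R_\p$, with maximal ideal $\m$, and $N$ by its
completion. The element $x$ still avoids the minimal primes of $N$, and
$H^2_\fa(-)$ is right exact on modules supported in $\Supp N$. Suppose that
$H^2_\fa(N)=H^2_\fa(N/xN)$ is nonzero. As $\dim N/xN\le2$, there is
$\q\in\Supp N/xN$ with $\dim R/\q=2$ and $\fa+\q$ primary to $\m$. Let $N_k$ be
the image of $N$ in $N_\q/\q^kN_\q$. Then $H^2_\fa(N)$ maps onto
$H^2_\fa(N_k)=H^2_\m(N_k)$, so $x$ kills the Matlis dual of $H^2_\m(N_k)$. By
local duality, the localization of this dual at $\q$ is the Matlis dual over
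$R_\q$ of $N_\q/\q^kN_\q$. Hence $xN_\q\subseteq\q^kN_\q$ for all $k$, and so
$xN_\q=0$. This is impossible, since $N_\q\ne0$ and $x$ avoids the minimal
primes of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmsmall}]
If $R$ is local, the associated primes of $H^n_\fa(M)$ are contractions of
associated primes of $H^n_\fa(\widehat M)$, and likewise for minimal primes. So
we may assume in all cases that $R$ is a homomorphic image of an excellent
regular ring.

Let $\Sigma$ be the set of associated primes of $H^n_\fa(M)$ in case (1), and
the set of its minimal primes in case (2). Suppose that $\Sigma$ is infinite,
and choose an ideal $\p$ maximal such that $V(\p)\cap\Sigma$ is infinite. Then
$\p$ is prime, and each $f\notin\p$ belongs to only finitely many elements of
$V(\p)\cap\Sigma$. Since $V(\p)$ is infinite, $\dim R/\p\ge1$, and
$\dim R/\p\ge2$ if $R$ is local. Thus $\hgt\p\le2$ in case (1), and $\hgt\p\le3$
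in case (2). In the latter case $\p$ is strictly contained in a minimal prime of
$H^n_\fa(M)$, so $H^n_\fa(M)_\p=0$. In both cases, Proposition~\ref{nodense}
gives an element $f\notin\p$ which belongs to infinitely many elements of
$V(\p)\cap\Sigma$, a contradiction.
\end{proof}

\end{document}
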